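\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\P{{\mathbb{P}}}
\def\B{{\mathbb{B}}}
\def\O{{\mathcal{O}}}

\begin{document}
\title{Chern slopes of surfaces of Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for any rational number $x$ with $3/4<x<3$, there are nonsingular complex projective surfaces $X$ such that
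\begin{itemize}
\item[a)] $K_X$ is ample,
\item[b)] $X$ has Picard number one and $H^1(X,\O_X)=0$,
\item[c)] and $c_1^2(X)/c_2(X)=x$.
\end{itemize}
In particular, the Chern slopes of surfaces of Picard number one leave no gap below the Bogomolov-Miyaoka-Yau bound $3$. The construction starts from a tricuspidal plane quartic together with eight of its tangent lines.
\end{abstract}

\maketitle

%-----------------------------------------------------------------------------
\section{Introduction} \label{s0}

The Chern slope $c_1^2(X)/c_2(X)$ of a minimal complex surface of general type $X$ is at most $3$, and it equals $3$ exactly when $X$ is a quotient of the unit ball $\B^2\subset \C^2$ \cite{Mi77,Y77,Mi84}. This is the Bogomolov-Miyaoka-Yau (BMY) theorem. Sommese \cite{So84} showed that every rational number in $[1/5,3]$ is a Chern slope. Later work asked which slopes survive when the topology of $X$ is prescribed. Roulleau and Urz\'ua \cite{RU15} proved density in $[2,3]$ for simply connected surfaces; see \cite{TU23,FL26} for other fundamental groups.

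In this article we prescribe the Picard number $\rho(X)$ instead, and we take the most restrictive value $\rho(X)=1$. Every curve on such a surface is ample, so there are no fibrations over curves and no curves of negative self-intersection. This excludes the surfaces of \cite{So84}, which are obtained by base change of fibrations, and those of \cite{RU15}, which contain many negative curves.

Surfaces of Picard number one are plentiful below slope $2$, thanks to the Noether-Lefschetz theorem for complete intersections. They also exist at slope $3$, for example the fake projective planes \cite{Mu79}. The interval $(2,3)$ is harder to reach. A branched cover of a fake projective plane has branch divisor comparable in size to the canonical class, and its slope falls well below $3$. A related difficulty was pointed out by Beauville in connection with Ulrich bundles; see the account in \cite{An26}. So we ask: \textit{Which numbers in $(2,3)$ are Chern slopes of surfaces of Picard number one? Is $3$ an isolated value?}

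We know of no earlier sequence of such surfaces with slopes tending to $3$ from below. Our main theorem answers both questions.

\begin{theorem}
Let $x$ be a rational number with $3/4<x<3$, and let $m$ be a positive integer. Then there are nonsingular complex projective surfaces $X$ such that
\begin{itemize}
\item[a)] $K_X$ is ample, and its numerical class is divisible by $m$,
\item[b)] $\rho(X)=1$ and $H^1(X,\O_X)=0$,
\item[c)] and $c_1^2(X)/c_2(X)=x$.
\end{itemize}
These surfaces are Kobayashi hyperbolic.
\end{theorem}

Since $c_1^2(X)\geq m^2$, each of these slopes is attained by infinitely many deformation types. Adding a fake projective plane, we obtain a complete description of the slopes which are at least $1$.

\begin{corollary}
A real number $x\geq 1$ is the Chern slope of a surface of general type of Picard number one if and only if $x$ is rational and $x\leq 3$.
\end{corollary}

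The construction has two parts. First, we produce compact ball quotients $T_n$, and finite groups $G_n$ of \emph{bounded} order, such that $T_n/G_n\simeq \P^2$ and $K_{T_n}$ is numerically $3n^2$ times the pullback of a line. Thus the invariant part of the Picard group has rank one, and it contains an ample, globally generated class which is negligible compared with $K_{T_n}$. Second, we use this class to replace $T_n$ by a finite cover on which $G_n$ acts freely. The cover creates no new invariant divisor classes, and its effect on the Chern slope tends to zero as $n$ grows.

Both parts have antecedents. Pulling back a configuration of curves by multiplication by $n$ on an abelian surface goes back to Hirzebruch \cite{Hi84}, and it is central in \cite{RU15}. Uluda\u{g} \cite{Ul04} obtained infinitely many ball quotient structures on $\P^2$ by lifting one of them through coverings $\P^2\to\P^2$, and we use the same mechanism. For us it is essential to start from an orbifold without cusps, since a cusp has no nonsingular finite cover. The one we use is derived from the Deligne-Mostow lattice with weights $\frac18(2,2,2,5,5)$ \cite{DM86}, but we verify what we need directly. (For ball quotient structures on $\P^2$ branched only along lines, see \cite{Ta26}.) The second part is a relative form of the Godeaux-Serre construction \cite{Se58}, close to the covers of Kresch and Vistoli \cite{KV04}. We carry it out in a cone rather than in a projective bundle, so that the Picard number does not go up, and we control divisor classes with the Lefschetz theorems of Ravindra and Srinivas \cite{RS06,RS09}.

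All varieties are defined over $\C$, and $\equiv$ denotes numerical equivalence. The sections are arranged as follows.

In \S\ref{s1} we describe a plane curve $B$ of degree $12$, and we show that the double plane branched along $B$ is a compact ball quotient.

In \S\ref{s2} we review the Latt\`es maps attached to the complete quadrilateral. Six of the components of $B$ form such a quadrilateral, and this gives the surfaces $T_n$.

In \S\ref{s3} we construct the covers of Picard number one, and we compute their Chern numbers.

In \S\ref{s4} we prove the main theorem. Reaching a given slope exactly comes down to finding a positive rational zero of a quadratic form in six variables.

\tableofcontents

%-----------------------------------------------------------------------------
\section{An arrangement of degree twelve and its orbifold Chern numbers} \label{s1}

Let $Y$ be a normal projective surface with only rational double points. Each $y\in\Sing Y$ is locally of the form $\C^2/\Gamma_y$ for a finite group $\Gamma_y\subset SL_2(\C)$. The \textit{orbifold Euler number} of $Y$ is
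$$e_{\text{orb}}(Y):=e(Y\setminus \Sing Y)+\sum_{y\in \Sing Y}\frac{1}{|\Gamma_y|}.$$
We will use the orbifold BMY theorem in the following form; see \cite{Mi84} for the inequality, and \cite{Ko85,KNS89} for the case of equality.

\begin{theorem}
If $K_Y$ is ample, then $K_Y^2\leq 3e_{\text{\rm orb}}(Y)$. If equality holds, then $Y\simeq \B^2/\Gamma$ for a cocompact lattice $\Gamma\subset PU(2,1)$ which acts freely outside a discrete subset of $\B^2$.
\label{unif}
\end{theorem}

We identify a point $[\lambda:u:v]\in\P^2$ with the polynomial
$$F(t)=\lambda t^3-ut^2+vt-\lambda,$$
taken up to a scalar. By passing to the roots, the affine plane $\{\lambda\neq 0\}$ becomes the set of unordered triples $\{a,b,c\}$ with $abc=1$, that is, the quotient of the torus $\{abc=1\}\subset(\C^*)^3$ by the symmetric group $S_3$. The discriminant of $F$ defines the quartic
$$\Delta:=\{u^2v^2-4\lambda(u^3+v^3)+18\lambda^2uv-27\lambda^4=0\}.$$
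For $\zeta\in\C^*$, let $\ell_\zeta$ be the line $\{F(\zeta)=0\}$. We write $\mu_k$ for the group of $k$-th roots of unity. Our arrangement is
$$B:=\Delta+\sum_{\zeta\in\mu_8}\ell_\zeta .$$

\begin{lemma}
The curve $B$ is reduced of degree $12$, and its singularities are
$$7D_4+7D_6+8A_1+2A_2+E_7.$$
\label{sing}
\end{lemma}

\begin{proof}
The line $\{\lambda=0\}$ meets $\Delta$ at $[0:1:0]$ and $[0:0:1]$, which are nonsingular points of $\Delta$, and it meets $\ell_\zeta$ at $[0:1:\zeta]$. These ten points are distinct, so $B$ is nonsingular there. We now go through the points $\{a,b,c\}$ of the affine plane.

\textbf{(a)} \textit{Three distinct roots.} The point is not on $\Delta$, and the lines of $B$ through it correspond to the roots which lie in $\mu_8$. If two roots lie in $\mu_8$, then so does the third. Hence the singular points of this kind are ordinary triple points $D_4$. There are $64$ ordered triples in $\mu_8$ with product $1$. One of them has three equal entries, and $3\cdot 7$ have exactly two equal entries. This leaves $42/6=7$ points.

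\textbf{(b)} \textit{Roots $\{a,a,c\}$, where $c=a^{-2}$ and $a^3\neq 1$.} A nearby monic polynomial factors uniquely as
$$F(t)=(t-w^{-1})(t^2-st+w),$$
with $(s,w)$ close to $(2a,a^2)$, and $(s,w)$ are local analytic coordinates. In these coordinates,
$$\Delta=\{4w=s^2\},\qquad \ell_a=\{w=as-a^2\},\qquad \ell_c=\{w=a^2\}.$$
So $\Delta$ is nonsingular, $\ell_a$ is simply tangent to it, and $\ell_c$ is transversal to both. If $a\in\mu_8\setminus\{1\}$, then both lines belong to $B$, and we get $7$ points of type $D_6$. If $a\in\mu_{16}\setminus\mu_8$, then only $\ell_c$ belongs to $B$, and we get $8$ nodes. For any other $a$, neither line belongs to $B$.

\textbf{(c)} \textit{Roots $\{\omega,\omega,\omega\}$, where $\omega^3=1$.} The group $S_3$ acts on the tangent space of the torus at $(\omega,\omega,\omega)$ by its reflection representation, so $\Delta$ has an ordinary cusp. If $\omega\neq1$, then no line of $B$ passes through the point, and we get $2$ points of type $A_2$. If $\omega=1$, then the only such line is $\ell_1$. Along the normalization $a\mapsto\{a,a,a^{-2}\}$ of the cusp, the equation of $\ell_1$ is $F(1)=(1-a)^2(1-a^{-2})$, which vanishes to order $3$ at $a=1$. Thus $\ell_1$ is the cuspidal tangent, and the singularity is $E_7$.
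\end{proof}

\begin{proposition}
There are a nonsingular compact ball quotient $S$ and a finite Galois cover $h\colon S\to\P^2$ such that $h$ has ramification index $2$ along every curve above $B$, and $\omega_S\simeq h^*\O_{\P^2}(3)$.
\label{ball}
\end{proposition}

\begin{proof}
Let $Y\to\P^2$ be the double cover branched along $B$. It has rational double points of the types listed in Lemma \ref{sing}, and $\omega_Y$ is the pullback of $\O_{\P^2}(3)$. So $K_Y$ is ample and $K_Y^2=18$. The minimal resolution $\widetilde Y$ has $K_{\widetilde Y}^2=18$ and $\chi(\O_{\widetilde Y})=11$; see \cite[III.7, V.22]{BHPV04}. Noether's formula gives $e(\widetilde Y)=114$.

There are $25$ singular points, and above them lie
$$7\cdot4+7\cdot 6+8\cdot 1+2\cdot 2+7=89$$
exceptional curves. A tree of $k$ nonsingular rational curves has Euler number $k+1$, and so $e(Y\setminus\Sing Y)=114-89-25=0$. The groups $\Gamma_y$ for $D_4,D_6,A_1,A_2,E_7$ have orders $8,16,2,3,48$ respectively. Therefore
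$$e_{\text{orb}}(Y)=\frac78+\frac7{16}+\frac82+\frac23+\frac1{48}=6=\frac13K_Y^2 .$$

By Theorem \ref{unif}, we have $Y\simeq\B^2/\Gamma$. By Selberg's lemma, $\Gamma$ has a torsion free subgroup $\Gamma'$ of finite index. Then $S':=\B^2/\Gamma'$ is a nonsingular projective surface, and $S'\to Y$ is finite and \'etale in codimension one. Let $h\colon S\to\P^2$ be the Galois closure of $S'\to\P^2$. Since $Y\to\P^2$ is Galois, every conjugate of $S'$ is \'etale in codimension one over $Y$, and hence so is $S$. By purity of the branch locus, $S\to S'$ is \'etale, and so $S$ is a nonsingular compact ball quotient. The assertions on the ramification of $h$ and on $\omega_S$ follow from the corresponding ones for $Y$.
\end{proof}

From now on we fix $h\colon S\to\P^2$, and we denote its Galois group by $G_S$.

%-----------------------------------------------------------------------------
\section{Latt\`es maps and ball quotients over the plane} \label{s2}

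By a \textit{complete quadrilateral} we mean the union of the six lines which join four points of $\P^2$ in general position. Any two are projectively equivalent, and one model is
$$Q:=\{u_1u_2u_3(u_1-u_2)(u_1-u_3)(u_2-u_3)=0\}.$$

\begin{lemma}
The curve $B$ contains a complete quadrilateral.
\label{quad}
\end{lemma}

\begin{proof}
Fix a generator $\zeta$ of $\mu_8$, and label the line $\ell_{\zeta^j}$ by $j\in\Z/8\Z$. Three distinct lines are concurrent when their labels add up to zero. So the triples
$$\{0,1,7\},\qquad\{0,3,5\},\qquad\{1,3,4\},\qquad\{4,5,7\}$$
define four distinct points. Any two of these triples share exactly one label, and the six labels obtained in this way are distinct. Hence no three of the four points are collinear, and the lines $0,1,3,4,5,7$ join them in pairs.
\end{proof}

We choose coordinates so that this quadrilateral is $Q$. The next lemma rests on the classical fact that $\P^2$ is the quotient of an abelian surface with branch locus $Q$; cf. \cite{KTY82}. We include the proof.

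\begin{lemma}
For every integer $n\geq1$ there is a finite morphism $\phi_n\colon\P^2\to\P^2$ such that $\phi_n^*\O_{\P^2}(1)\simeq\O_{\P^2}(n^2)$, the branch locus of $\phi_n$ is contained in $Q$, and the ramification index of $\phi_n$ along any curve is $1$ or $2$.
\label{lattes}
\end{lemma}

\begin{proof}
Let $E$ be the elliptic curve $y^2=z^3-z$. The function $z\colon E\to\P^1$ is the quotient by $\pm1$, and it is branched at $0,\infty,1,-1$. The automorphism $\iota(z,y)=(-z,\sqrt{-1}\,y)$ induces $z\mapsto-z$, and the translation by the $2$-torsion point $\varepsilon=(0,0)$ induces $z\mapsto-1/z$. Let $\Omega$ be the finite group of automorphisms of $E\times E$ generated by the maps $(\pm1,\pm1)$, the exchange of the factors, the map $(\iota,\iota)$, and the translation by $(\varepsilon,\varepsilon)$. We compute the quotient by $\Omega$ in three steps,
$$\pi\colon E\times E\longrightarrow\P^1\times\P^1\longrightarrow\P^2\longrightarrow\P^2.$$
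The first map is $(z,z')$, and the second is $[s_0:s_1:s_2]=[1:z+z':zz']$. The two remaining generators of $\Omega$ send $[s_0:s_1:s_2]$ to $[s_0:-s_1:s_2]$ and to $[s_2:-s_1:s_0]$. They generate the group of sign changes of the homogeneous coordinates $s_1$, $s_0+s_2$, $s_0-s_2$. So we can take as third map
$$[u_1:u_2:u_3]=[s_1^2:(s_0+s_2)^2:4s_0s_2].$$

The branch curves of the first map are sent to $u_3=0$ and $u_1=u_2$. The branch curve of the second map is sent to $u_1=u_3$. The third map is branched along $u_1=0$, $u_2=0$, and $u_2=u_3$. These six lines are distinct, and so the Galois cover $\pi$ is branched exactly along $Q$, with ramification index $2$.

Multiplication by $n$ on $E\times E$ commutes with $(\pm1,\pm1)$, with the exchange of the factors, and with $(\iota,\iota)$. Moreover $n\varepsilon\in\{0,\varepsilon\}$. So it sends $\Omega$-orbits into $\Omega$-orbits, and there is a morphism $\phi_n$ with
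$$\phi_n\circ\pi=\pi\circ[n].$$
It is finite of degree $n^4$, which gives $\phi_n^*\O_{\P^2}(1)\simeq\O_{\P^2}(n^2)$. Since $[n]$ is \'etale, $\phi_n\circ\pi$ has ramification index $2$ along the curves above $Q$, and is unramified elsewhere. The claim follows because ramification indices are multiplicative.
\end{proof}

We keep track of Chern numbers with the following notation.

\begin{definition}
Let $T$ be a nonsingular projective surface, let $f\colon T\to\P^2$ be a finite morphism, and let $H$ be the pullback of a line. We say that $f$ has \textit{type} $(\kappa,\tau)$ if
$$K_T\equiv\kappa H\qquad\text{and}\qquad c_1^2(T)-2c_2(T)=\tau H^2.$$
\end{definition}

If $\kappa>0$, then $K_T$ is ample, and
\begin{equation}\label{slope}
\frac{\tau}{\kappa^2}=1-2\,\frac{c_2(T)}{c_1^2(T)}.
\end{equation}

\begin{proposition}
For every $n\geq1$ there are a connected finite \'etale cover $T_n\to S$, and a finite Galois cover $f_n\colon T_n\to\P^2$ of type $(3n^2,3n^4)$ whose Galois group $G_n$ is a subgroup of $G_S$.
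\label{tower}
\end{proposition}

\begin{proof}
The morphisms $h$ and $\phi_n$ define two finite extensions of the function field of $\P^2$. Let $T_n$ be the normalization of $\P^2$ in a compositum of them. We have finite morphisms $p_n\colon T_n\to S$ and $f_n\colon T_n\to\P^2$ with $h\circ p_n=\phi_n\circ f_n$, and $f_n$ is Galois with group $G_n\subset G_S$.

The morphism $\phi_n$ is branched only along $Q\subset B$, with indices dividing $2$, whereas $h$ has index $2$ along every curve above $B$. By Abhyankar's lemma, $p_n$ is \'etale in codimension one. Since $S$ is nonsingular, $p_n$ is \'etale by purity. Hence $T_n$ is a nonsingular ball quotient, and
$$\omega_{T_n}\simeq p_n^*h^*\O_{\P^2}(3)\simeq f_n^*\O_{\P^2}(3n^2).$$
Finally, $c_1^2(T_n)-2c_2(T_n)=\frac13c_1^2(T_n)=3n^4H^2$.
\end{proof}

%-----------------------------------------------------------------------------
\section{Covers of Picard number one} \label{s3}

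For a normal variety $Z$, we denote by $\Cl(Z)$ its group of Weil divisors modulo linear equivalence. If a finite group $G$ acts on a normal projective variety $Z$, then pullback gives an isomorphism
\begin{equation}\label{inv}
\Cl(Z/G)\otimes\Q\simeq(\Cl(Z)\otimes\Q)^G;
\end{equation}
see \cite[Ex.1.7.6]{Fu98}. We recall the main theorems of \cite{RS06} and \cite{RS09}. It matters for us that neither of them requires very ampleness.

\begin{theorem}[Ravindra-Srinivas]
Let $Z$ be a normal projective variety, and let $g\colon Z\to\P^M$ be a morphism such that $g^*\O(1)$ is ample.
\begin{itemize}
\item[1.] If $\dim Z\geq4$, and $D$ is the pullback of a general hyperplane, then $\Cl(Z)\to\Cl(D)$ is an isomorphism.
\item[2.] If $\dim Z=3$, the sheaf $(g_*\omega_Z)(1)$ is globally generated, and $D$ is the pullback of a very general hyperplane, then $\Cl(Z)\to\Cl(D)$ is an isomorphism.
\end{itemize}
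\label{rs}
\end{theorem}

The hypothesis of the second part always holds for a fourth power in our situation.

\begin{lemma}
Let $W$ be a normal projective threefold with finitely many singular points, and let $g\colon W\to\P^M$ be a morphism such that $A:=g^*\O(1)$ is ample. If $D$ is the pullback of a very general quartic hypersurface, then $\Cl(W)\simeq\Cl(D)$.
\label{nl}
\end{lemma}

\begin{proof}
Let $\nu\colon\widetilde W\to W$ be a resolution of singularities. The vanishing theorems of Grauert-Riemenschneider and Kawamata-Viehweg \cite[\S4.3]{La04} give
$$H^i(W,\nu_*\omega_{\widetilde W}\otimes A^k)=0\qquad\text{for } i>0,\ k>0.$$
The inclusion $\nu_*\omega_{\widetilde W}\subset\omega_W$ has cokernel of finite support, so the same vanishing holds for $\omega_W\otimes A^k$. As $g$ is finite and $\dim W=3$, we get $H^i(\P^M,(g_*\omega_W)(4-i))=0$ for all $i>0$. By Castelnuovo-Mumford regularity \cite[\S1.8]{La04}, the sheaf $(g_*\omega_W)(4)$ is globally generated. We now apply part 2 of Theorem \ref{rs} to the composition of $g$ with the fourth Veronese embedding.
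\end{proof}

Let us consider the following data.
\begin{itemize}
\item A nonsingular projective surface $T$ with an action of a finite group $G$, such that $(\Pic(T)\otimes\Q)^G$ has dimension one.
\item A finite $G$-invariant morphism $f\colon T\to\P^2$ of type $(\kappa,\tau)$.
\item A representation $V$ of $G$ of dimension $r\geq1$, such that the fixed subspace of every element $\gamma\neq1$ has codimension at least $3$.
\item A positive multiple $e$ of $|G|$, and a positive integer $a$. We put $d:=4e$.
\end{itemize}

\begin{proposition}
For these data, there is a nonsingular projective surface $X$ such that $\Pic(X)\otimes\Q$ has dimension one, together with a finite morphism $X\to\P^2$ of type
$$\big(\kappa+r(d-1)a,\ \tau-r(d^2-1)a^2\big).$$
Moreover, some finite \'etale cover of $X$ has a finite morphism to $T$.
\label{cover}
\end{proposition}

\begin{proof}
The line bundle $L:=f^*\O_{\P^2}(a)$ is ample and globally generated. It has a natural $G$-linearization, for which the stabilizer of any point of $T$ acts trivially on the fiber. We consider the cone
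$$J:=\Proj\Big(\bigoplus_{k\geq0}H^0(T,L^k)\otimes\Sym V^*\Big),$$
where $V^*$ is placed in degree one. It is a normal projective variety of dimension $r+2$. Since $L$ is globally generated, the elements of degree one have no common zero on $J$. Thus $\O_J(1)$ is an ample and globally generated line bundle, and it is $G$-linearized. The vertex $\Lambda\simeq\P^{r-1}$ of $J$ has codimension $3$. Its complement is the total space of the vector bundle $L\otimes V$, with projection $\varpi\colon J\setminus\Lambda\to T$, and $\O_J(1)$ restricts to $\varpi^*L$ there.

Let $\Sigma\subset J$ be the union of $\Lambda$ and the fixed loci of all $\gamma\neq1$. Outside $\Lambda$, a fixed point of $\gamma$ lies above a fixed point $t\in T$, and belongs to $L_t\otimes V^\gamma$. So $\Sigma$ has codimension at least $3$, that is, $\dim\Sigma\leq r-1$.

Let $P:=J/G$. It is a normal projective variety, and $J\setminus\Sigma\to P\setminus(\Sigma/G)$ is an \'etale morphism of nonsingular varieties. We have $G$-equivariant isomorphisms
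$$\Cl(J)\simeq\Pic(J\setminus\Lambda)\simeq\Pic(T),$$
and so $\Cl(P)\otimes\Q$ has dimension one by \eqref{inv}. Given a point of $J$, there is a section $s$ of $\O_J(1)$ which vanishes nowhere on its orbit. Then $\big(\prod_{\gamma\in G}\gamma s\big)^{e/|G|}$ is an invariant section of $\O_J(e)$ which does not vanish at that point. Hence the invariant sections of $\O_J(e)$ define a morphism $g\colon P\to\P^M$ such that $g^*\O(1)$ pulls back to $\O_J(e)$. In particular, $g^*\O(1)$ is ample.

We cut $P$ successively with the pullbacks by $g$ of $r-1$ general quartic hypersurfaces. By the theorems of Bertini and Seidenberg, each intersection is normal, irreducible, and nonsingular outside $\Sigma/G$. We arrive at a threefold $W$ which meets $\Sigma/G$ in finitely many points, and $\Cl(W)\simeq\Cl(P)$ by part 1 of Theorem \ref{rs}. (If $r=1$, then $W=P$.) Let $X\subset W$ be the pullback of a very general quartic hypersurface. It misses $\Sigma/G$, it is nonsingular and irreducible, and $\Pic(X)\simeq\Cl(W)$ by Lemma \ref{nl}. Therefore $\Pic(X)\otimes\Q$ has dimension one.

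Let $\widetilde X\subset J\setminus\Sigma$ be the preimage of $X$. It is \'etale over $X$, and it is a nonsingular complete intersection of $r$ divisors in $|\O_J(d)|$. Since $\widetilde X$ is projective and $\varpi$ is affine, the restriction $\varpi\colon\widetilde X\to T$ is finite. The $G$-invariant morphism $f\circ\varpi$ descends to a finite morphism $X\to\P^2$.

It remains to compute the type. In the Grothendieck group of $\widetilde X$, the class of the tangent bundle is
$$[\mathcal T_{\widetilde X}]=\varpi^*\big([\mathcal T_T]+r[L]-r[L^d]\big).$$
Both $c_1$ and $2\,\text{ch}_2=c_1^2-2c_2$ are additive. So, if $H$ is the pullback of a line to $\widetilde X$, then
$$K_{\widetilde X}\equiv(\kappa-ra+rda)H$$
and
$$c_1^2(\widetilde X)-2c_2(\widetilde X)=(\tau+ra^2-rd^2a^2)H^2.$$
The same relations hold on $X$, because $\widetilde X\to X$ is finite and \'etale.
\end{proof}

We note that $\dim\Pic(X)\otimes\Q=1$ implies both $\rho(X)=1$ and $H^1(X,\O_X)=0$, since the group of points of a nonzero complex abelian variety has infinite rank.

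%-----------------------------------------------------------------------------
\section{Realization of Chern slopes} \label{s4}

Let $\alpha,\beta$ be positive integers. We define a linear form and a quadratic form in the six variables $N,a_0,a_1,\ldots,a_4$ by
\begin{equation}\label{forms}
\kappa:=3N+\alpha a_0+3\sum_{i=1}^4a_i,\qquad \tau:=3N^2-\beta a_0^2-15\sum_{i=1}^4a_i^2.
\end{equation}

\begin{lemma}
Let $\theta$ be a rational number with $-5/3<\theta<1/3$, and let $m$ be a positive integer. Then the equation $\tau=\theta\kappa^2$ has a solution in positive integers $N,a_0,\ldots,a_4$, all divisible by $m$, such that $N$ is a perfect square.
\label{quadric}
\end{lemma}

\begin{proof}
The rational quadratic form $\Phi:=\tau-\theta\kappa^2$ differs from the nondegenerate form $\tau$ by a form of rank at most one, and so it has rank at least $5$. We have
$$\Phi(1,0,0,0,0,0)=3-9\theta>0,\qquad\Phi(0,0,1,0,0,0)=-15-9\theta<0.$$
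By continuity, $\Phi$ takes both signs on the connected open set $\R_{>0}^6$. Hence it has a real zero there.

We claim that the rational zeros of $\Phi$ are dense in its real zeros. By Meyer's theorem \cite[IV.3.2]{Se73}, a nondegenerate indefinite rational quadratic form of rank at least $5$ has a nontrivial rational zero, and so it splits off a hyperbolic plane. We apply this to a complement of the radical of $\Phi$. After a rational linear change of coordinates, we get
$$\Phi=y_1y_2+\Psi(y_3,\ldots,y_6).$$
Given a real zero with $y_1\neq0$, we approximate $y_1,y_3,\ldots,y_6$ by rational numbers and solve for $y_2$. The case $y_2\neq0$ is symmetric. A real zero with $y_1=y_2=0$ is a limit of the real zeros $(\epsilon,0,y_3,\ldots,y_6)$ with $\epsilon\neq 0$. This proves the claim.

So $\Phi$ has a zero in $\Q_{>0}^6$. By homogeneity, it has a zero $(N',a_0',\ldots,a_4')$ in positive integers. We multiply this vector by $m^2N'$.
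\end{proof}

We now assemble the construction. Let $V$ be the sum of three copies of the regular representation of $G_S$. The fixed subspace in $V$ of any element $\gamma\neq1$ has codimension at least $3$. We put
$$r:=\dim V,\qquad e:=|G_S|,\qquad d:=4e,$$
$$\alpha:=r(d-1),\qquad\beta:=r(d^2-1).$$
These numbers depend only on the cover $h\colon S\to\P^2$ fixed in \S\ref{s1}.

Let $x$ be a rational number with $3/4<x<3$, and let $m$ be a positive integer. Then $\theta:=1-2/x$ satisfies $-5/3<\theta<1/3$. We take $N=n^2$ and $a_0,\ldots,a_4$ as in Lemma \ref{quadric}.

By Proposition \ref{tower}, there is a Galois cover $f_n\colon T_n\to\P^2$ of type $(3N,3N^2)$ with group $G_n\subset G_S$. Since $T_n/G_n\simeq\P^2$, the space $(\Pic(T_n)\otimes\Q)^{G_n}$ has dimension one by \eqref{inv}. So we can apply Proposition \ref{cover} to $f_n$, the restriction of $V$ to $G_n$, and the integers $e$ and $a_0$. We obtain a surface $X_0$ with $\dim\Pic(X_0)\otimes\Q=1$, and a finite morphism $X_0\to\P^2$ of type
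$$(3N+\alpha a_0,\ 3N^2-\beta a_0^2).$$

For $i=1,\ldots,4$, we apply Proposition \ref{cover} to $X_{i-1}\to\P^2$ with the trivial group, the representation $\C$, and the integers $1$ and $a_i$. Let $X_i$ be the resulting surface. Each of these steps adds $(3a_i,-15a_i^2)$ to the type. Hence $X:=X_4$ has $\dim\Pic(X)\otimes\Q=1$, and it has a finite morphism to $\P^2$ whose type is the pair $(\kappa,\tau)$ of \eqref{forms}.

As $\kappa$ is a positive multiple of $m$, the class $K_X\equiv\kappa H$ is ample and numerically divisible by $m$. By \eqref{slope},
$$1-2\,\frac{c_2(X)}{c_1^2(X)}=\frac{\tau}{\kappa^2}=\theta=1-\frac2x,$$
and so $c_1^2(X)/c_2(X)=x$.

Finally, $X$ is finite over $X_0$, and a finite \'etale cover of $X_0$ is finite over the ball quotient $T_n$. A nonconstant holomorphic map $\C\to X$ would thus produce a nonconstant holomorphic map $\C\to\B^2$, which is impossible. By Brody's theorem, $X$ is Kobayashi hyperbolic.

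We have proved the result announced in \S\ref{s0}.

\begin{theorem}
Let $x$ be a rational number with $3/4<x<3$, and let $m$ be a positive integer. Then there are nonsingular complex projective surfaces $X$ such that
\begin{itemize}
\item[a)] $K_X$ is ample, and its numerical class is divisible by $m$,
\item[b)] $\rho(X)=1$ and $H^1(X,\O_X)=0$,
\item[c)] and $c_1^2(X)/c_2(X)=x$.
\end{itemize}
These surfaces are Kobayashi hyperbolic.
\label{main}
\end{theorem}

\begin{remark}
To approach the BMY bound, one needs neither Lemma \ref{quadric} nor the last four covers. For $a_0=1$ and any $n$, the surface $X_0$ already has Picard number one, and
$$\frac{c_1^2(X_0)}{c_2(X_0)}=\frac{2(3n^2+\alpha)^2}{(3n^2+\alpha)^2-3n^4+\beta}.$$
This is less than $3$, and it tends to $3$ as $n\to\infty$. At the other end, the number $3/4$ comes from the use of quartics in Lemma \ref{nl}, and it is not the smallest slope in Picard number one. For instance, a very general quintic in $\P^3$ has slope $1/11$.
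\end{remark}

\begin{remark}
The surfaces in Theorem \ref{main} are regular, but their fundamental groups are infinite, because a finite \'etale cover of each of them dominates $S$. We do not know whether simply connected surfaces of Picard number one can have Chern slope arbitrarily close to $3$.
\end{remark}

%-----------------------------------------------------------------------------
\end{document}
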